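\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\def\Sp{\mathbb{S}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[Prescribed Weingarten curvature without symmetry]{The prescribed Weingarten curvature problem and its $L_p$ version without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of Alexandrov and Chern of prescribing the $k$th mean curvature of a closed convex hypersurface in $\R^{n+1}$ as a function $f$ of the normal. We show that every positive smooth $f$ is realized by a convex hypersurface which is smooth and strictly convex apart from at most one flat facet. In $\R^3$ this surface is unique up to translation. Consequently, $f$ is the mean curvature of a smooth, closed, strictly convex surface if and only if a canonical vector, which depends nonlocally on $f$, vanishes. For all $k<n$, we prove that no finite family of integrals of $f$ and its derivatives decides solvability. We also solve the prescribed $L_p$ curvature problem for $1<p<k+1$ without evenness, with at most one singular point.
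\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq 2$, $p\geq 1$ and $0\leq l<k\leq n$. This paper concerns the following question.

\medskip
\textit{For which positive smooth functions $f$ on $\Sp^n$ is there a closed, strictly convex hypersurface $\Sigma\subset\R^{n+1}$ with}
\begin{equation}\label{main}
\frac{H_k(\kappa)}{H_l(\kappa)}=f(\nu)\<X,\nu\>^{1-p}\ ?
\end{equation}

\noindent We write $X$, $\nu$ and $\kappa$ for the position vector, the outer unit normal and the principal curvatures, and $H_k=\sigma_k/\binom nk$. Strict convexity means that all $\kappa_i>0$.

For $p=1$ and $l=0$, we obtain the prescribed Weingarten curvature equation
\begin{equation}\label{wein}
H_k(\kappa)=f(\nu).
\end{equation}
The case $k=n$ is the Minkowski problem. It is solvable if and only if
\begin{equation}\label{mink}
\int_{\Sp^n}\frac{x}{f(x)}\,dx=0,
\end{equation}
see Nirenberg \cite{Ni}, Pogorelov \cite{Po} and Cheng-Yau \cite{CY}. The case $k<n$, which includes the mean curvature, goes back to Alexandrov \cite{Al} and Chern \cite{Ch}. The main existence results are due to Guan-Guan \cite{GG}, who proved (1) and (2) below, and to Sheng-Trudinger-Wang \cite{STW}, who proved (3).

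\medskip
\noindent\textbf{Theorem A.} Let $1\leq k<n$ and let $f$ be positive and smooth.
\begin{enumerate}
\item If $f$ is invariant under a group of isometries of $\Sp^n$ without fixed points, then \eqref{wein} has a smooth, closed, strictly convex solution.
\item Condition \eqref{mink} is neither necessary nor sufficient for such a solution to exist.
\item For some $a\in\R^{n+1}$, such a solution exists with $f(x)\exp\<a,x\>$ in place of $f$.
\end{enumerate}

\medskip
Thus $f$ has either to be symmetric or to be changed on the whole sphere. Some restriction is unavoidable. The integrals of $\nu$ and of $H_k\nu$ over $\Sigma$ both vanish, which excludes $f=1+\frac12x_{n+1}$, for example (cf.\ Bueno-G\'alvez-Mira \cite{BGM}). Mei-Wang-Weng \cite{MWW} single out the search for necessary and sufficient conditions as an open problem; see also \cite{GLZ}. To our knowledge it has been open even for surfaces in $\R^3$.

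Our first result shows that the whole obstruction can be placed at one normal direction. A \emph{facet} is an $n$-dimensional face.

\begin{thm}\label{thm1}
Let $1\leq k<n$. For every positive smooth function $f$ on $\Sp^n$, there is a convex body $K\subset\R^{n+1}$ with $C^1$ boundary $\Sigma$ for which one of the following holds.
\begin{enumerate}
\item $\Sigma$ is smooth, strictly convex, and satisfies \eqref{wein}.
\item $\Sigma$ has exactly one facet $P$, with normal $e$. The hypersurface $\Sigma\setminus P$ is smooth, strictly convex, and satisfies \eqref{wein}. Its Gauss map is a diffeomorphism onto $\Sp^n\setminus\{e\}$.
\end{enumerate}
\end{thm}

We call such a body a \emph{generalized solution}. For $k=n$, one is obtained by adding an atom to the measure $dx/f$ and applying Minkowski's theorem; Alarc\'on-Souam \cite{AS} used atoms in this way for constant Gauss curvature. For $k<n$ we have no such theorem to apply, and the normal $e$ is part of the unknown.

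In $\R^3$ the two alternatives exclude each other, and the generalized problem is well posed. Let $S_j(K,\cdot)$ denote the $j$th area measure of $K$.

\begin{thm}\label{thm2}
Let $n=2$ and $k=1$. For every positive smooth function $f$ on $\Sp^2$, the generalized solution $K_f$ is unique up to translation. There is a smooth, closed, strictly convex surface with mean curvature $f(\nu)$ if and only if
\begin{equation}\label{crit}
\mathcal M(f):=\int_{\Sp^2}\frac{x}{f(x)}\,dS_1(K_f,x)=0.
\end{equation}
Otherwise $K_f$ has a facet of area $|\mathcal M(f)|$, whose normal points along $-\mathcal M(f)$. The map $\mathcal M$ is continuous for the $C^2$ norm, and $\mathcal M(f\circ R^{-1})=R\mathcal M(f)$ for $R\in O(3)$.
\end{thm}

For general $k$ the corresponding vector is $\int xf^{-1}dS_{n-k}$, and $S_0$ is the Lebesgue measure. So \eqref{crit} is the counterpart of \eqref{mink}. Theorem \ref{thm2} contains Alexandrov's uniqueness theorem \cite{Al} for smooth mean curvature data and, by equivariance, Theorem A (1) for $n=2$. Uniqueness fails if two facets are allowed, since the convex part of any nodoid with $H_1=1$ can be closed up by two discs.

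Condition \eqref{crit} is implicit, as it involves $K_f$, and we do not obtain uniqueness or a criterion for $n\geq3$. The next result shows, in every dimension and for all quotients with $k<n$, that an explicit criterion like \eqref{mink} does not exist. A \emph{local integral} is a functional
\[
\mathcal I(f)=\int_{\Sp^n}\Phi(x,f,\nabla f,\dots,\nabla^mf)\,dx,
\]
where $m$ is arbitrary and $\Phi$ is a smooth function on the $m$-jets of positive functions. Call $f$ \emph{solvable} if \eqref{main} with $p=1$ has a smooth, closed, strictly convex solution.

\begin{thm}\label{thm3}
Let $p=1$ and $0\leq l<k<n$.
\begin{enumerate}
\item A local integral that vanishes on all solvable functions vanishes identically.
\item For any local integrals $\mathcal I_1,\dots,\mathcal I_N$, there are positive smooth functions $f$ and $\tilde f$ such that $f$ is solvable, $\tilde f$ is not, and $\mathcal I_j(f)=\mathcal I_j(\tilde f)$ for all $j$.
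\end{enumerate}
\end{thm}

We turn to $p>1$, with $l=0$ and $k<n$. For $p>k+1$, existence for all $f$ is due to Guan-Ren-Wang \cite{GRW} and Lee \cite{Lee}. The eigenvalue problem $p=k+1$ was solved in \cite{Lee} for even $f$ and in \cite{MWW} for all $f$. For $1<p<k+1$, Hu-Ivaki \cite{HI} proved existence for even $f$. We remove the evenness assumption. As in the work of Chou-Wang \cite{CW} on $k=n$, the origin is then allowed to lie on the hypersurface.

\begin{thm}\label{thm4}
Let $l=0$, $1\leq k<n$ and $1<p<k+1$. For every positive smooth function $f$ on $\Sp^n$, there is a convex body $K$ containing the origin such that $\partial K\setminus\{0\}$ is smooth, strictly convex, and satisfies $\<X,\nu\>>0$ and \eqref{main}.
\end{thm}

The existence results rest on a curvature estimate of Pogorelov type \cite{Po} for the product of the support function and the largest principal radius. This product also appears in the work of Brendle-Choi-Daskalopoulos \cite{BCD}. For $p=1$ we place the origin \emph{outside} the body, so that the support function cuts off the region where the equation fails. For Theorem \ref{thm2}, the classical index argument of Hopf and Alexandrov (see \cite{Al,GM}) is not enough, because two facets account exactly for the Euler characteristic of $\Sp^2$. We replace the facets by logarithmic poles and study the adjoint equation.

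From now on, $f$ denotes a positive smooth function.

\medskip
\textbf{Organization of the paper.} Section \ref{sec2} contains background material. In Section \ref{sec3}, we establish the a priori estimates for $p=1$ and prove Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}. Section \ref{sec4} treats $1<p<k+1$.

\section{Preliminaries}\label{sec2}
Let $\sigma$ be the round metric and $A_u:=\nabla^2u+u\sigma$. We extend functions on $\Sp^n$ to be homogeneous of degree one, and write $D$ for Euclidean derivatives. On a connected open set, $A_u=0$ if and only if $u$ is linear. In an orthonormal frame, the derivative $A_{ijs}$ of $A=A_u$ is totally symmetric, and
\begin{equation}\label{comm}
A_{11ii}=A_{ii11}+A_{11}-A_{ii}\quad\text{for each }i.
\end{equation}
In the \emph{chart at} $e\in\Sp^n$ we use capital letters: $U(y):=u(e+y)$ for $y\in e^\perp$. Then $D^2U$ is $\sqrt{1+|y|^2}$ times the pull-back of $A_u$ under central projection.

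We refer to \cite{Sch} for the following facts. Let $u$ be the support function of a convex body $K$. The face $K^x$ with normal $x$ is the subdifferential of $u$ at $x$. Where $u$ is smooth and $A_u>0$, the map $Du=\nabla u+ux$ inverts the Gauss map, and the eigenvalues $\lambda_1\geq\dots\geq\lambda_n$ of $A_u$ are the principal radii. Every $u\in C^2(\Sp^n)$ with $A_u>0$ is a support function. The measures $S_j(K,\cdot)$ depend weakly continuously on $K$, satisfy $\int x\,dS_j=0$, and have density $H_j(A_u)$ where $u$ is smooth. For $j<n$ they have no atoms, while $S_n(K,\{e\})$ is the area $|K^e|$.

For $l=0$, Equation \eqref{main} becomes $F(A_u)=\phi u^q$, where
\[
F(A):=\Big(\frac{H_n(A)}{H_{n-k}(A)}\Big)^{1/k}=H_k(A^{-1})^{-1/k},\qquad \phi:=f^{-1/k},\qquad q:=\frac{p-1}k.
\]
On positive definite matrices, $F$ is elliptic, concave and homogeneous of degree one, with $F(I)=1$. In particular, $F(A+B)\geq F(A)+F(B)$ and $F(A)\leq\frac1n\operatorname{tr}A$. We denote its derivatives by $F^{ij}$ and $F^{ij,rs}$.

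\begin{lem}\label{alg}
Let $A=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with $\lambda_1\geq\dots\geq\lambda_n>0$, and let $B$ be symmetric. Then
\begin{enumerate}
\item $F^k\leq\binom nk\lambda_1^{k-1}\lambda_n$;
\item $\lambda_1F^{11}\leq F/n$;
\item $-F^{ij,rs}B_{ij}B_{rs}\geq\frac2{\lambda_1}\sum_{i>1}F^{ii}B_{1i}^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\kappa_i=1/\lambda_i$. Then (1) says that $\sigma_k(\kappa)\geq\kappa_1^{k-1}\kappa_n$. Next, $\lambda_iF^{ii}=F\kappa_i\sigma_{k-1}(\kappa|i)/(k\sigma_k(\kappa))$, where the indices after the bar are omitted from $\kappa$, and
\[
\kappa_i\sigma_{k-1}(\kappa|i)-\kappa_1\sigma_{k-1}(\kappa|1)=(\kappa_i-\kappa_1)\sigma_{k-1}(\kappa|1i)\geq0\qquad(i>1).
\]
So $\lambda_1F^{11}\leq\lambda_iF^{ii}$, which gives (2). For distinct eigenvalues,
\[
-F^{ij,rs}B_{ij}B_{rs}=-\sum_{i,j}\frac{\partial^2F}{\partial\lambda_i\partial\lambda_j}B_{ii}B_{jj}+2\sum_{i<j}\frac{F^{jj}-F^{ii}}{\lambda_i-\lambda_j}B_{ij}^2 .
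\]
By concavity, the first term and all the quotients are nonnegative. Moreover, $\lambda_1F^{11}\leq\lambda_iF^{ii}$ is equivalent to $(F^{ii}-F^{11})/(\lambda_1-\lambda_i)\geq F^{ii}/\lambda_1$. This proves (3), and the general case follows by continuity.
\end{proof}

By (1), an upper bound for $A_u$ and a positive lower bound for $F(A_u)$ make the equation uniformly elliptic. The Evans-Krylov theorem and Schauder theory then give local estimates of all orders.

The next lemma is a variant, without symmetry, of the non-collapsing argument of Guan \cite{G}.

\begin{lem}\label{fat}
Let $K\ni0$ be a convex body with diameter $d$ and minimal width $b=u(w)+u(-w)$. Suppose that, for some $N>0$ and $\gamma>1$,
\[
u(\cos s\,w+\sin s\,\tau)\leq N(b+d\,s^\gamma)
\]
for all unit vectors $\tau\perp w$ and all $0\leq s\leq\frac14$. Then $K$ contains a ball of radius $c(n,N,\gamma)\,d$.
\end{lem}
\begin{proof}
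For $X\in K$ we have $|\<X,w\>|\leq b$, hence $\sin s\,\<X,\tau\>\leq(N+1)b+Nd\,s^\gamma$. As $\sin s\geq s/2$,
\[
d\leq2\max_K|X|\leq2b+4(N+1)b/s+4Nd\,s^{\gamma-1}.
\]
Fixing $s$ with $4Ns^{\gamma-1}\leq\frac12$ gives $d\leq Cb$. By John's lemma, the inradius is at least $b/(2n+2)$.
\end{proof}

We use the mod 2 degree of Smale \cite{Sm} in the following form. Properness need not be assumed, since a Fredholm map is proper on a closed neighbourhood of any compact set.

\begin{lem}\label{deg}
Let $\mathcal O$ be an open subset of a Banach space, and let $(t,z)\mapsto G_t(z)$ be a smooth map from $[0,1]\times\mathcal O$ to a Banach space, with compact zero set. Suppose that each $G_t$ is Fredholm of index zero, and that $G_0$ has exactly one zero, at which its derivative is invertible. Then $G_1$ has a zero.
\end{lem}

\section{Case $p=1$}\label{sec3}

\subsection{A priori estimates}
The main point of the following theorem is that nothing is assumed about $F(A_u)$ near $e$.

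\begin{thm}\label{est}
Let $e\in\Sp^n$ and $0<\eps\leq\frac14$. Suppose that $u\in C^4(\Sp^n)$ satisfies $A_u>0$ on $\Sp^n$ and $F(A_u)=\phi$ on $\{|x-e|>\eps\}$. Then the body $K$ with support function $u$ has diameter at most $C$, and
\begin{equation}\label{two}
C^{-1}|x-e|^{2k-2}\sigma\leq A_u(x)\leq C|x-e|^{-2}\sigma\qquad\text{for }|x-e|\geq4\eps.
\end{equation}
Here $C$ depends only on $n$, $k$, $\min\phi$ and $\|\phi\|_{C^2}$.
\end{thm}

We begin with the curvature estimate, in which $u$ may change sign.

\begin{lem}\label{pog}
Let $u\in C^4(\Sp^n)$ with $A_u>0$. Put $\psi=F(A_u)$ and $\rho^2=|Du|^2=u^2+|\nabla u|^2$. If $u^2\nabla^2\psi\geq-\Lambda\rho^2\psi\sigma$ on $\{u>0\}$ for some $\Lambda\geq0$, then
\[
u\lambda_1\leq(1+\Lambda)\max_{\Sp^n}\rho^2 .
\]
\end{lem}
\begin{proof}
Let $u\lambda_1$ attain its positive maximum at $x_0$. Choose an orthonormal frame that diagonalizes $A(x_0)$, with $A_{11}=\lambda_1$, and extend it by parallel transport along the geodesics from $x_0$. Then $\log u+\log A_{11}$ has a local maximum at $x_0$. At this point $A_{11i}/\lambda_1=-u_i/u$, and therefore
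\begin{equation}\label{max}
0\geq\sum_iF^{ii}\Big(\frac{u_{ii}}u+\frac{A_{11ii}}{\lambda_1}-2\frac{u_i^2}{u^2}\Big).
\end{equation}
By homogeneity, $\sum F^{ii}u_{ii}=\psi-u\sum F^{ii}$. Differentiating $F(A)=\psi$ twice, and using \eqref{comm} and Lemma \ref{alg} (3) with $B_{ij}=A_{ij1}$, we get
\[
\sum_iF^{ii}A_{11ii}\geq\psi_{11}-\psi+\lambda_1\sum_iF^{ii}+2\lambda_1\sum_{i>1}F^{ii}\frac{u_i^2}{u^2}.
\]
When these are inserted in \eqref{max}, the terms $\sum F^{ii}$ cancel, and so do the gradient terms with $i>1$. What remains is
\[
0\geq\frac\psi u+\frac{\psi_{11}-\psi}{\lambda_1}-2F^{11}\frac{u_1^2}{u^2}.
\]
Multiply by $u^2\lambda_1/\psi$. By Lemma \ref{alg} (2),
\[
u\lambda_1\leq u^2+\frac2nu_1^2-\frac{u^2\psi_{11}}\psi\leq(1+\Lambda)\rho^2.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{est}}]
Let $d$ be the diameter of $K$, and choose $\Lambda\geq0$ with $\nabla^2\phi\geq-\Lambda\phi\sigma$. Translate $K$ so that $0\in K$. Fix $x_0$ with $\delta:=|x_0-e|\geq4\eps$, and put $z=4d\delta^{-2}(e-x_0)$. Then
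\[
\<z,e\>=2d,\qquad\<z,x_0\>=-2d,\qquad|z|=4d/\delta.
\]
For $|x-e|\leq\eps$ we have $\<z,x\>\geq d\geq u(x)$. Hence $\hat u=u-\<z,\cdot\>$ satisfies $F(A_{\hat u})=\phi$ on $\{\hat u>0\}$. Also $\hat u(x_0)\geq2d$ and $|D\hat u|\leq6d/\delta$. Lemma \ref{pog} gives
\begin{equation}\label{scale}
\lambda_1(x_0)\leq18(1+\Lambda)\,d\,|x_0-e|^{-2}.
\end{equation}

It remains to bound $d$. Choose a direction $w$ of minimal width with $\<w,e\>\leq0$. Points within distance $\frac14$ of $w$ satisfy $|x-e|\geq1$, so $\lambda_1\leq Cd$ there. Move the origin to $Du(w)$. Then $g(s)=u(\cos s\,w+\sin s\,\tau)$ satisfies $g(0)=g'(0)=0$ and $g''\leq g''+g\leq Cd$ on $[0,\frac14]$. By Lemma \ref{fat} with $\gamma=2$, the body $K$ contains a ball of radius $r=cd$.

Now move the origin to the centre of this ball, so that $u\geq r$. The function $(u-r/2)/|\<x,e\>|$ attains its infimum $m$ over the open hemisphere $\{\<x,e\><0\}$ at some point $x_1$. Thus $u-r/2+m\<x,e\>$ has the local minimum $0$ at $x_1$, and $A_u(x_1)\geq\frac r2\sigma$. The equation holds at $x_1$, so $r\leq2\max\phi$ and $d\leq C$. Finally, \eqref{two} follows from \eqref{scale} and Lemma \ref{alg} (1).
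\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We first show that an isolated singularity of the support function either comes from a facet or is removable.

\begin{lem}\label{remov}
Suppose that the support function $u$ of a convex body $K$ is smooth on $\Sp^n\setminus\{e\}$, with $A_u>0$ and $F(A_u)=\phi$ there. Then $K$ is a generalized solution.
\end{lem}
\begin{proof}
If a boundary point had two normals, then $u$ would be linear on the arc joining them, contrary to $A_u>0$. So $\partial K$ is $C^1$, and if $K^e$ is a facet, alternative (2) holds. Assume that $\dim K^e<n$. We show that $u$ is smooth at $e$.

Let $Z$ be a skew-symmetric matrix of operator norm at most one, let $R_t=\exp(tZ)$, and consider, for small $t>0$, the support function
\[
\bar u=\tfrac12(u\circ R_t+u\circ R_{-t})+Nt^2.
\]
If $N$ is large in terms of $\|\phi\|_{C^2}$, then away from the points $R_{\pm t}e$,
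\begin{equation}\label{sub}
F(A_{\bar u})\geq\tfrac12(\phi\circ R_t+\phi\circ R_{-t})+Nt^2>\phi .
\end{equation}
In the chart at $e$ we have $\bar U-U\leq N't^2$ on $\{|y|=1\}$, with $N'$ independent of $t$ and $Z$. We claim that the same inequality holds for $|y|\leq1$.

If not, then for all $\zeta$ in a small ball about $0$, the function $\bar U-U+\<\zeta,y\>$ attains its maximum over $\{|y|\leq1\}$ at an interior point $y_\zeta$. If $y_\zeta$ corresponds to none of $e,R_{\pm t}e$, then $A_{\bar u}\leq A_u$ there, contradicting \eqref{sub}. If $y_\zeta\neq0$ corresponds to $R_{\pm t}e$, then every subgradient of $\bar U$ at $y_\zeta$ equals $DU(y_\zeta)-\zeta$. This happens for at most two values of $\zeta$. So $y_\zeta=0$ for all other $\zeta$. Fix a subgradient $\zeta_0$ of $\bar U$ at $0$. Then
\[
U(y)-U(0)\geq\bar U(y)-\bar U(0)+\<\zeta,y\>\geq\<\zeta_0+\zeta,y\>.
\]
Hence $\partial U(0)$ has interior points in $e^\perp$. But $\partial U(0)$ is a translate of $K^e$. This contradiction proves the claim.

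For $x\neq e$ near $e$ and a unit tangent vector $\tau$ at $x$, choose $Z$ with $R_tx=\cos t\,x+\sin t\,\tau$. Letting $t\to0$ in the claim gives $\nabla^2u(\tau,\tau)\leq C$. With Lemma \ref{alg} (1), we obtain $C^{-1}\sigma\leq A_u\leq C\sigma$ on $\Sp^n\setminus\{e\}$. Thus $U$ is $C^{1,1}$ near $0$. It solves a concave, uniformly elliptic equation with smooth dependence on $y$ almost everywhere, hence in the viscosity sense. By \cite[Theorems 6.6 and 8.1]{CC} and Schauder theory, $U$ is smooth, and alternative (1) holds.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Fix $0<\eps\leq\frac14$. As in Theorem A (3), we compensate for the translations by an unknown vector $\xi\in\R^{n+1}$, but here it modifies the data only in a small cap. Let $\vartheta$ be smooth, nondecreasing and unbounded, with $\vartheta=0$ on $(-\infty,1]$. Put
\[
\chi_\xi(x)=\vartheta\big(\<\xi,x\>-(1-\tfrac{\eps^2}2)|\xi|\big),\qquad
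\phi_{t,\xi}=t\phi+(1-t)\Big(1+\frac{\<\xi,x\>}{2\sqrt{1+|\xi|^2}}\Big).
\]
The function $\chi_\xi\geq0$ vanishes identically for small $\xi$, so it is smooth in $(\xi,x)$. It is supported in $\{|x-\xi/|\xi||\leq\eps\}$, and $\int\chi_\xi\to\infty$ as $|\xi|\to\infty$. The functions $\phi_{t,\xi}$ are uniformly positive and uniformly bounded in every $C^m$. Define
\begin{gather*}
\mathcal O=\Big\{u\in C^{4,\alpha}(\Sp^n):A_u>0,\ \int_{\Sp^n}ux\,dx=0\Big\}\times\R^{n+1},\\
G_t(u,\xi)=F(A_u)-\phi_{t,\xi}-\chi_\xi\in C^{2,\alpha}(\Sp^n).
\end{gather*}
There are $n+1$ constraints and $n+1$ parameters, so $G_t$ is Fredholm of index zero.

Suppose that $G_t(u,\xi)=0$. The origin is the Steiner point of the corresponding body and therefore lies in it. Theorem \ref{est}, applied with $\phi_{t,\xi}$, gives $0\leq u\leq C$. Hence
\[
\int_{\Sp^n}\chi_\xi\leq\int_{\Sp^n}F(A_u)\leq\frac1n\int_{\Sp^n}(\Delta u+nu)\leq C,
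\]
and $|\xi|\leq C(\eps)$. Now $\phi_{t,\xi}+\chi_\xi$ is bounded in every $C^m$. Applying Theorem \ref{est} with this function and arbitrary $e$, we get $C(\eps)^{-1}\sigma\leq A_u\leq C(\eps)\sigma$, and then estimates of all orders. So the zero set of $G$ is compact.

Let $G_0(u,\xi)=0$ and $\psi=\phi_{0,\xi}+\chi_\xi$. Then $dS_{n-k}=\psi^{-k}dS_n$, so
\[
\int_{\Sp^n}(\psi^{-k}-1)\<\xi,x\>\,dS_n=0.
\]
Since $\psi-1$ has the sign of $\<\xi,x\>$, this forces $\xi=0$. Thus $H_k(\kappa)=1$, and $u=1$ by the Liebmann-S\"uss theorem. The derivative of $G_0$ at $(1,0)$ is the isomorphism $(v,\zeta)\mapsto\frac1n(\Delta v+nv)-\frac12\<\zeta,x\>$.

By Lemma \ref{deg}, $G_1$ has a zero. We obtain a smooth $u_\eps$ with $A_{u_\eps}>0$, and a point $e_\eps$, such that $F(A_{u_\eps})=\phi$ on $\{|x-e_\eps|>\eps\}$. The constant in Theorem \ref{est} does not depend on $\eps$. Along a sequence $\eps\to0$, we therefore have $e_\eps\to e$ and $u_\eps\to u$, uniformly on $\Sp^n$ and smoothly on compact subsets of $\Sp^n\setminus\{e\}$. The limit is a support function that satisfies \eqref{two} and $F(A_u)=\phi$ for all $x\neq e$. As $A_u>0$ there, the corresponding convex set has interior points. Lemma \ref{remov} completes the proof.
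\end{proof}

For any generalized solution $K$ with exceptional normal $e$, we have $f^{-1}S_{n-k}=S_n-|K^e|\delta_e$. Hence
\begin{equation}\label{vec}
\int_{\Sp^n}\frac x{f(x)}\,dS_{n-k}(K,x)=-|K^e|\,e .
\end{equation}

\subsection{Proof of Theorem \ref{thm2}}
In this subsection $n=2$ and $k=1$. We consider operators
\begin{equation}\label{L}
Lv=a^{ij}(A_v)_{ij},\qquad (a^{ij})\text{ smooth and positive definite}.
\end{equation}
Where two solutions $u_1,u_2$ are smooth, $v=u_1-u_2$ satisfies $Lv=0$ with $a^{ij}=\int_0^1F^{ij}(A_{u_2}+tA_v)\,dt$. The first lemma is classical; cf.\ \cite{Al,HW}.

\begin{lem}\label{loc}
Let $Lv=0$ on a connected open set $\Omega\subset\Sp^2$, and suppose that $v$ is not linear.
\begin{enumerate}
\item For every $e\in\Sp^2$, the function $\<Dv,e\>$ has no local extremum in $\Omega$.
\item The zeros of $A_v$ are isolated, and $\det A_v<0$ elsewhere. The eigenlines of the positive eigenvalue form a line field with negative index at each zero.
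\end{enumerate}
\end{lem}
\begin{proof}
In the chart at $x_0\in\Omega$, the equation reads $b^{ij}V_{ij}=0$. Choose a linear complex coordinate $z$ in which $b^{ij}(0)\partial_{ij}$ is the Laplacian. By strong unique continuation \cite{Ar}, $V$ does not agree with an affine function to infinite order. Its Taylor expansion is therefore
\[
V=\text{affine}+\Theta+O(|z|^{m+1}),\qquad\Theta=\operatorname{Re}(cz^m),\quad c\neq0,\quad m\geq2 .
\]
Write $e=\alpha x_0+\beta$ with $\beta\perp x_0$. Then $\<Dv,e\>=\partial_\beta V+\alpha(V-\<y,DV\>)$. Its leading nonconstant term is $\partial_\beta\Theta$ if $\beta\neq0$, and $(1-m)\alpha\Theta$ otherwise. Both change sign, which proves (1).

By ellipticity, $A_v$ is zero or indefinite at each point. Any two line fields on which an indefinite form is positive are homotopic, so the index can be computed from $D^2\Theta$. It equals $(2-m)/2$, and $m\geq3$ at a zero of $A_v$.
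\end{proof}

Next we exclude a pair of poles of opposite signs. The map $W$ in the proof is reminiscent of the work of Cheng \cite{Cheng} on eigenfunctions on $\Sp^2$ and of the null space representation of Lov\'asz \cite{Lo}. Our operator need not be self-adjoint.

\begin{lem}\label{poles}
Let $L$ be of the form \eqref{L} on all of $\Sp^2$. If $e_1\neq e_2$ and $c_1,c_2>0$, then no distribution $v$ satisfies $Lv=c_1\delta_{e_1}-c_2\delta_{e_2}$.
\end{lem}
\begin{proof}
By Lemma \ref{loc} (1), $\ker L$ consists of the linear functions. Since $L$ has index zero, $\ker L^*$ has dimension three. A basis of it defines a smooth map $W:\Sp^2\to\R^3$. We claim that $W,\nabla_1W,\nabla_2W$ are linearly independent at every point.

Suppose that they are dependent at $x_0$. Then some distribution $T\neq0$ of order at most one, supported at $x_0$, annihilates $\ker L^*$. By the Fredholm alternative, $Lv_0=T$ has a solution, which is smooth away from $x_0$. Take the chart at $x_0$ and the coordinate $z$ as above. By the parametrix construction \cite[Sections 18.1 and 18.2]{Ho}, the leading singularity of $V_0$, and of its derivatives, is that of the equation with frozen coefficients. So for some $c\neq0$,
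\[
D^2V_0=D^2\operatorname{Re}(c/z)+o(|z|^{-3})\qquad\text{or}\qquad D^2V_0=c\,D^2\log|z|+o(|z|^{-2}),
\]
according as $T$ has order one or zero. In particular, $A_{v_0}$ has no zeros near $x_0$. The line field of Lemma \ref{loc} has index $\frac32$ or $1$ at $x_0$, and negative index at its finitely many other singular points. By the Poincar\'e-Hopf theorem the indices add up to $2$. This contradiction proves the claim.

It follows that $W/|W|:\Sp^2\to\Sp^2$ is a local diffeomorphism, hence a covering, hence injective. But pairing $Lv=c_1\delta_{e_1}-c_2\delta_{e_2}$ with $W$ would give $c_1W(e_1)=c_2W(e_2)$.
\end{proof}

The equation for $u_1-u_2$ degenerates at the normal of a facet, so Lemma \ref{poles} does not apply directly. We need some information on the edge of the facet, which comes from the standard blow-up method for obstacle problems (cf.\ \cite{Ca}).

\begin{lem}\label{edge}
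Let $u$ be the support function of a generalized solution with a facet $P=K^e$. In the chart at $e$, let $\tau(y)$ be a unit vector orthogonal to $y$. Then $(D^2U)^{-1}(\tau,\tau)\to0$ as $y\to0$.
\end{lem}
\begin{proof}
We may assume that $P\subset e^\perp$. Near $P$ the surface is a graph $\{Z-h(Z)e\}$, where $h\geq0$ is convex and $C^1$, with zero set $P$. Near $0$, the function $U$ is the Legendre transform of $h$. Thus $y=Dh(Z)$ and $(D^2U)^{-1}=D^2h(Z)$, and $Z$ approaches $P$ as $y\to0$. Outside $P$,
\[
\operatorname{div}\big(Dh/\sqrt{1+|Dh|^2}\big)=2f(\nu).
\]
By convexity, $D^2h$ is bounded there. So $Dh$ is Lipschitz near $P$.

Let $Z_j\in\partial P$ and $r_j\to0$, and put $h_j(Y)=r_j^{-2}h(Z_j+r_jY)$. Along a subsequence, $(P-Z_j)/r_j$ converges to a closed convex set $P_\infty$, and $h_j\to h_\infty$ in $C^1_{\rm loc}$. The limit is convex, has Lipschitz gradient, and vanishes on $P_\infty$ together with its gradient. By Schauder estimates, the convergence is in $C^2_{\rm loc}$ outside $P_\infty$, where $\Delta h_\infty=2f(e)$.

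Suppose that $P$ has a corner, and take all $Z_j$ equal to it. Then $P_\infty$ is a sector of opening in $(0,\pi)$. For $\zeta\in P_\infty$, the convex function $h_\infty$ vanishes on the ray through $\zeta$, so $g=-\partial_\zeta h_\infty\geq0$ everywhere. Outside $P_\infty$ the function $g$ is harmonic. Since $P_\infty$ spans the plane, we can choose $\zeta$ so that $g>0$ there. Take a slightly smaller sector $\{0\leq\theta\leq\omega\}$ of the complement, with $\omega>\pi$. The maximum principle gives $g\geq c\,r^{\pi/\omega}\sin(\pi\theta/\omega)$ in this sector for $r\leq1$, with $c>0$. This contradicts $g=O(r)$. Hence $\partial P$ is $C^1$.

Now take any sequence of points $Z_j+r_j\eta_j$ outside $P$ with $r_j\to0$, where $Z_j$ is the nearest point of $P$ and $|\eta_j|=1$. We may assume that $\eta_j\to\eta$. Since $\partial P$ is $C^1$, we have $P_\infty=\{\<Y,\eta\>\leq0\}$. Uniqueness in the Cauchy problem for harmonic functions gives $h_\infty=f(e)\<Y,\eta\>_+^2$. At the chosen points, therefore, $Dh/|Dh|\to\eta$ and $D^2h\to2f(e)\,\eta\otimes\eta$. The assertion follows.
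\end{proof}

\begin{lem}\label{surg}
Let $u_1,u_2$ be the support functions of generalized solutions for the same $f$. Suppose that the first has a facet with normal $e$, and that $u_2$ is smooth at $e$. Then $v=u_1-u_2$ can be changed, in a compact subset of an arbitrarily small neighbourhood $\Omega$ of $e$, to a function $\tilde v$ with the following properties. On $\Omega\setminus\{e\}$ it is smooth and $\det A_{\tilde v}<0$. In the chart at $e$,
\[
\tilde V=c\log|y|+\text{affine}\quad\text{near }y=0,\qquad c>0.
\]
\end{lem}
\begin{proof}
Linear functions play no role. So we may assume that the origin is a relative interior point of the facet, and that $U_2=O(|y|^2)$. Then $\<y,DU_1\>\geq U_1\geq2c_0|y|$ for some $c_0>0$. For small $y\neq0$ we get $\<y,DV\>\geq c_0|y|$ and $|DV|\leq C$. So for small $t>0$, the level set $\{V=t\}$ near $0$ is a smooth closed curve, star-shaped about $0$, and its unit tangent $T$ satisfies $|\<T,\tau\>|\geq c_0/C$. By the Cauchy-Schwarz inequality,
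\[
\<T,\tau\>^2\leq D^2U_1(T,T)\cdot(D^2U_1)^{-1}(\tau,\tau).
\]
Lemma \ref{edge} now shows that $D^2V(T,T)\to+\infty$ as $y\to0$. Hence the small level curves have positive curvature. Also $D^2V\neq0$, and so $\det D^2V<0$, near $0$.

Let $s(\theta,t)$ be the support function of $\{V=t\}$, and let $\eta=(\cos\theta,\sin\theta)$. Then $y=s\eta+s_\theta\eta'$ and $DV=\eta/s_t$. Dividing the Jacobians of these two maps gives
\begin{equation}\label{det}
\det D^2V=-\frac{s_{tt}}{s_t^4(s+s_{\theta\theta})}.
\end{equation}
So for all small $t_0>0$ and $0<t<2t_0$,
\begin{equation}\label{three}
s+s_{\theta\theta}>0,\qquad s_t>0,\qquad s_{tt}>0 .
\end{equation}
Choose $r>0$ smaller than the minima of $s$ and $s+s_{\theta\theta}$ at $t=t_0$. Let $\alpha$ be smooth and convex, with $\alpha=0$ on $(-\infty,-1]$ and $\alpha(0)=1$. For $-\infty<t\leq t_0$, replace $s$ by
\[
r\exp\big(\mu(t-t_0)\big)+\alpha\big(\mu(t-t_0)\big)\big(s(\theta,t_0)-r\big).
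\]
This function satisfies \eqref{three} and agrees with $s$ at $t_0$. For small $\mu>0$, the $t$-derivative of the combined function jumps upwards at $t_0$. Mollification in $t$ therefore preserves \eqref{three} near $t_0$. On compact sets away from $t_0$ the mollifications converge in $C^2$, so they can be joined to the unmollified function by a fixed cut-off.

We obtain a smooth $\tilde s$ that satisfies \eqref{three} for all $t<2t_0$, equals $s$ for $t\geq\frac32t_0$, and equals $r\exp(\mu(t-t_0))$ for very negative $t$. The curves with support functions $\tilde s(\cdot,t)$ foliate a punctured neighbourhood of $0$. Let $\tilde V=t$ on these curves. Then $\det D^2\tilde V<0$ by \eqref{det}, and $\tilde V=t_0+\mu^{-1}\log(|y|/r)$ near $0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $u_1,u_2$ be the support functions of two generalized solutions, and let $v=u_1-u_2$.

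Suppose first that both are smooth away from the same point $e$. This includes the case where one of them is smooth everywhere. As $x\to e$, we have $\<Du_i(x),e\>=u_i(x)+\<Du_i(x),e-x\>\to u_i(e)$. So $\<Dv,e\>$ extends continuously to $\Sp^2$, and it attains its maximum or its minimum at a point other than $e$. By Lemma \ref{loc} (1), $v$ is linear.

Otherwise the two bodies have facets with normals $e_1\neq e_2$. Apply Lemma \ref{surg} to $v$ at $e_1$ and to $-v$ at $e_2$, and call the resulting modification of $v$ by $\tilde v$. Every point of $\Sp^2$ has a neighbourhood carrying a smooth positive definite tensor $a$ with $a^{ij}(A_{\tilde v})_{ij}=0$ away from $e_1,e_2$. Indeed, near $e_i$ we use the Laplacian of the chart, where $\det A_{\tilde v}<0$ we use $(A_{\tilde v}^2)^{-1/2}$, and elsewhere we use the original coefficients. A partition of unity yields an operator \eqref{L} on $\Sp^2$ with $L\tilde v=c_1\delta_{e_1}-c_2\delta_{e_2}$ and $c_1,c_2>0$. This contradicts Lemma \ref{poles}, and uniqueness is proved.

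The criterion \eqref{crit} and the description of the facet follow from uniqueness and \eqref{vec}. Equivariance also follows from uniqueness. Finally, let $f_j\to f$ in $C^2$. The bodies $K_{f_j}$ are those constructed in the proof of Theorem \ref{thm1}, so they have bounded diameters and satisfy \eqref{two} uniformly. After translations, every subsequence has a further subsequence along which the exceptional normals converge to some $e$, and the support functions converge uniformly on $\Sp^2$ and in $C^2_{\rm loc}(\Sp^2\setminus\{e\})$. By elliptic regularity, Lemma \ref{remov} and uniqueness, the limit is $K_f$. The weak continuity of $S_1$ gives $\mathcal M(f_j)\to\mathcal M(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Now $n\geq2$ and $0\leq l<k<n$. With $\varphi=1/f$, the equation is
\[
Q(A_u):=\frac{H_{n-l}(A_u)}{H_{n-k}(A_u)}=\varphi .
\]
Its linearization $L_uv=Q^{ij}(A_v)_{ij}$ is elliptic when $A_u>0$. We regard a local integral $\mathcal I$ as a functional of $\varphi$, and denote its Euler-Lagrange expression by $E[\varphi]$. The derivative of $u\mapsto\mathcal I(Q(A_u))$ in the direction $v$ is $\int v\,\mathcal G[u]$, where
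\[
\mathcal G[u]:=L_u^*E[Q(A_u)].
\]
The value of $\mathcal G[u]$ at a point depends only on $A_u$ near that point. We need an elementary gluing lemma.

\begin{lem}\label{glue}
Let $x_1,\dots,x_N\in\Sp^n$ be distinct, and let $u_j$ be smooth near $x_j$ with $A_{u_j}>0$. Then there is $u\in C^\infty(\Sp^n)$ with $A_u>0$ and $A_u=A_{u_j}$ near each $x_j$.
\end{lem}
\begin{proof}
Take an ellipsoid whose support function agrees with $u_j$ to second order at $x_j$, and cut off the difference in a small ball. The cut-off difference is small in $C^2$. So we may assume that $u_j$ is defined on $\Sp^n$, with $0<A_{u_j}<r\sigma$ for some $r$ and all $j$. Add linear functions so that $r-u_j$ and its gradient vanish at $x_j$. Then $r-u_j$ is the support function of a smooth, strictly convex body with the origin on its boundary, so it is positive away from $x_j$.

Put $w_j=u_j-r+\delta\<x,x_j\>$. For small $\delta>0$ the sets $\{w_j\geq-\delta/2\}$ are disjoint. Let $\vartheta$ be smooth and convex, with $\vartheta(t)=0$ for $t\leq-\delta/2$ and $\vartheta(t)=t$ for $t\geq\delta/2$. Then $0\leq\vartheta'\leq1$ and $\vartheta\geq t\vartheta'$. Set $u=r+\sum_j\vartheta(w_j)$. On $\{w_j\geq-\delta/2\}$,
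\[
A_u=(1-\vartheta')r\sigma+\vartheta'A_{u_j}+\vartheta''\,dw_j\otimes dw_j+(\vartheta-w_j\vartheta')\sigma>0 .
\]
Outside these sets $u=r$, and near $x_j$ we have $A_u=A_{u_j}$.
\end{proof}

\begin{lem}\label{null}
If $\mathcal G[u]=0$ for all $u\in C^\infty(\Sp^n)$ with $A_u>0$, then $\mathcal I$ is constant.
\end{lem}
\begin{proof}
We first find a local solution of $Q(A_u)=1$, with $A_u>0$, for which $\nabla_jQ^{ij}\neq0$. On any solution, $H_{n-k}Q^{ij}=H_{n-l}^{ij}-H_{n-k}^{ij}$. The right side is divergence free, because $A_u$ is a Codazzi tensor. Hence
\[
\nabla_jQ^{ij}=-Q^{ij}\nabla_j\log H_{n-k}(A_u),
\]
and it suffices to make $H_{n-k}(A_u)$ nonconstant. Let $u$ depend only on the polar angle $\theta$. The eigenvalues of $A_u$ are $\lambda=u''+u$ and, with multiplicity $n-1$, $\mu=u+u'\cot\theta$. They satisfy $\mu'=(\lambda-\mu)\cot\theta$. Near $\lambda=\mu=1$, the equation $Q=1$ is an ordinary differential equation $\lambda=\ell(\mu)$, and $\ell(\mu)\neq\mu$ for $\mu\neq1$. If $H_{n-k}(\ell(\mu),\mu,\dots,\mu)$ were constant, we would have $H_{n-k}=H_{n-l}=1$. Since $1\leq n-k<n-l$, the equality case of Maclaurin's inequality would then force $\mu=1$. So this function has nonzero derivative at some $\mu_0\neq1$. Solving the differential equation with $\mu(\pi/4)=\mu_0$ gives the required solution.

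Next we show that $w:=E[1]$ vanishes. The identity $\mathcal G[1]=0$ reads $\Delta w+nw=0$, so $w=\<\zeta,x\>$ for some $\zeta$. Suppose that $\zeta\neq0$, and choose $x_0\perp\zeta$. Rotate the local solution so that, at $x_0$, the vector $\nabla_jQ^{ij}$ is a nonzero multiple of $\zeta$. Extend it by Lemma \ref{glue}. At $x_0$ we get the contradiction
\[
0=L_u^*w=Q^{ij}(A_w)_{ij}+2w_i\nabla_jQ^{ij}+w\nabla_i\nabla_jQ^{ij}=2\zeta_i\nabla_jQ^{ij}\neq0.
\]

Finally, fix any finite jet of a positive function at a point $x_1$. By the Cauchy-Kovalevskaya theorem, it is the jet of $Q(A_{u_1})$ for some local $u_1$ with $A_{u_1}>0$. Glue $u_1$ to $u_2=1$ at another point $x_2$. For the resulting $u$, the function $E[Q(A_u)]$ lies in $\ker L_u^*$ and vanishes near $x_2$. By unique continuation \cite{Ar}, it vanishes at $x_1$. Thus $E\equiv0$, and $\mathcal I$ is constant on the convex set of positive functions.
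\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
Part (1) follows at once from Lemma \ref{null}.

For (2), we first check that unsolvable data are dense in the $C^\infty$ topology. Every solvable $\varphi$ lies in one of the sets
\[
\mathcal Z_j=\{Q(A_u):\|u\|_{C^{2,1/2}}\leq j,\ A_u\geq\sigma/j\},
\]
which are closed in $C^0$. Suppose that the solvable data had an interior point. By Baire's theorem, some $\mathcal Z_j$ would contain all smooth functions in a ball of a Sobolev space $W^{s,2}$ with $s$ large, and hence the whole ball. By elliptic regularity, this ball would lie in the image of $\{u\in W^{s+2,2}:A_u>0,\ \int ux\,dx=0\}$ under $u\mapsto Q(A_u)$. But this is a smooth Fredholm map of index $-(n+1)$, so its image is meagre by the Sard-Smale theorem \cite{Sm}.

We may discard those $\mathcal I_j$ that are affine functions of the others, and so assume that no nontrivial linear combination of $\mathcal I_1,\dots,\mathcal I_N$ is constant. If none remains, we are done. Otherwise, by Lemma \ref{null}, the vectors $(\mathcal G_1[u](x),\dots,\mathcal G_N[u](x))$ span $\R^N$ as $u$ and $x$ vary. Choose pairs $(u_i,x_i)$ that give a basis. By continuity, the $x_i$ can be taken distinct. Lemma \ref{glue} then gives a single $u$ for which the functions $\mathcal G_1[u],\dots,\mathcal G_N[u]$ are linearly independent.

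For small $t\in\R^N$, put $u_t=u+\sum_it_i\mathcal G_i[u]$. The derivative of $t\mapsto(\mathcal I_j(Q(A_{u_t})))_j$ at $0$ is the Gram matrix of these functions, so it is invertible. Hence the values of $(\mathcal I_j)_j$ on solvable data cover a neighbourhood of its value at $Q(A_u)$. Any unsolvable $\tilde\varphi$ close enough to $Q(A_u)$ has its value in this neighbourhood.
\end{proof}

\section{Case $1<p<k+1$}\label{sec4}
Here $l=0$ and $0<q<1$. To keep the origin inside the body, we approximate $F(A_u)=\phi u^q$ by
\begin{equation}\label{app}
F(A_u)=\phi\,g(u),\qquad g(s)=\frac{s^{1+q}}{s+\eps},\quad\eps>0.
\end{equation}
The function $\omega(s):=sg'/g=q+\eps/(s+\eps)$ satisfies
\begin{equation}\label{g}
q\leq\omega\leq2,\qquad s^2g''/g=\omega^2-\omega+s\omega'\geq-\tfrac12 .
\end{equation}

\subsection{A priori estimates}
The gradient estimate below is that of Hu-Ivaki \cite{HI}, in the form given in \cite{MWW}, adapted to \eqref{app}. Together with Lemmas \ref{fat} and \ref{pog}, it yields bounds that require no symmetry.

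\begin{thm}\label{estp}
Let $u\in C^4(\Sp^n)$ be a positive solution of \eqref{app} with $A_u>0$, and let $\beta=q/2$. Then
\[
u\leq C,\qquad|\nabla u^{1-\beta}|\leq C,\qquad u\lambda_1\leq C,
\]
where $C$ depends only on $n$, $k$, $q$, $\min\phi$ and $\|\phi\|_{C^2}$.
\end{thm}
\begin{proof}
Put $\psi=\phi g(u)$, $\rho=|Du|$ and $M=\max u$. At a maximum point of $\log\rho-\beta\log u$, diagonalize $A$. There $\rho_i/\rho=\beta u_i/u$ and $(\rho^2/2)_{ii}=\sum_su_sA_{iis}+\lambda_i^2-u\lambda_i$. Hence
\[
0\geq\frac{\<\nabla u,\nabla\psi\>+\sum F^{ii}\lambda_i^2-u\psi}{\rho^2}-\frac{\beta\psi}u+\beta\sum F^{ii}+(\beta-2\beta^2)\sum F^{ii}\frac{u_i^2}{u^2}.
\]
Since $\beta<\frac12$, the three terms containing $F^{ii}$ are nonnegative. Drop them and multiply by $u\rho^2/\psi$. By \eqref{g},
\[
0\geq q|\nabla u|^2-|\nabla\log\phi|\,u|\nabla u|-u^2-\tfrac q2\rho^2 .
\]
So $\rho\leq Cu$ at this point. It follows that $\rho\leq CM^{1-\beta}u^\beta$, and hence $|\nabla u^{1-\beta}|\leq CM^{1-\beta}$, everywhere.

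Let $d\geq M$ be the diameter of the body, and let $w$ be a direction of minimal width $b$. Since $u(w)\leq b$, integration from $w$ gives the hypothesis of Lemma \ref{fat} with $\gamma=1/(1-\beta)$. So the body contains a ball of radius $cM$, with centre $z$, say. At a minimum point of $u-\<z,\cdot\>$ we have $A_u\geq cM\sigma$. Thus $cM\leq M^q\max\phi$, and $M\leq C$.

Finally, for any unit direction, labelled by the index $1$, \eqref{g} and $A_{11}>0$ give
\[
\frac{u^2\psi_{11}}\psi=\frac{u^2\phi_{11}}\phi+2\omega uu_1\frac{\phi_1}\phi+\frac{u^2g''}gu_1^2+\omega u(A_{11}-u)\geq-C\rho^2 .
\]
Lemma \ref{pog} yields $u\lambda_1\leq C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
We solve \eqref{app} by degree theory and let $\eps\to0$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm4}}]
Let $\phi_t=1-t+t\phi$ and $G_t(u)=F(A_u)-\phi_tg(u)$. Choose $m_0,m_1>0$ with $m_0\leq\phi_t\leq m_1$ for all $t\in[0,1]$. If $u>0$, $A_u>0$ and $G_t(u)=0$, then evaluation at the minimum and at the maximum $M$ of $u$ gives
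\[
m_1(\min u)^q\geq\eps,\qquad M+\eps\geq m_0M^q .
\]
Fix $c_0>0$ with $m_0c_0^q>2c_0$, and let $\eps<c_0$. Then $M\neq c_0$. By Theorem \ref{estp} and Lemma \ref{alg} (1), the zero set of $G$ in $[0,1]\times\mathcal O$ is compact, where
\[
\mathcal O=\{u\in C^{4,\alpha}(\Sp^n):u>0,\ A_u>0,\ \max u>c_0\}.
\]

We show that the zeros of $G_0$ are constant. Let $R$ be the reflection in a hyperplane $w^\perp$. Then $v=u-u\circ R$ satisfies $Lv=cv$, where $L$ has the form \eqref{L} and $c$ is a positive function, because $g'>0$. On the hemisphere $\{\<x,w\>>0\}$, the number $m=\sup v/\<x,w\>$ is finite, since $v$ vanishes on the boundary. Suppose that $m>0$. Then $h=m\<x,w\>-v\geq0$ satisfies $(L-c)h=-cm\<x,w\><0$. The strong maximum principle and Hopf's lemma give $h\geq\delta\<x,w\>$ for some $\delta>0$, contradicting the definition of $m$. So $v\leq0$ on the hemisphere, and the same argument applies to $-v$. Thus $u$ is invariant under all reflections, and is constant.

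A constant $u_0$ is a zero of $G_0$ exactly when $u_0^q-u_0=\eps$. The left side is concave in $u_0$ and exceeds $\eps$ at $c_0$. So there is exactly one such $u_0>c_0$, and it tends to $1$ as $\eps\to0$. The linearization at $u_0$ is $\frac1n\Delta+1-g'(u_0)$. It is invertible for small $\eps$, since $g'(u_0)\to q\in(0,1)$. By Lemma \ref{deg}, Equation \eqref{app} has a solution $u_\eps\in\mathcal O$.

By Theorem \ref{estp}, a sequence $u_\eps$ with $\eps\to0$ converges uniformly to a support function $u\geq0$ with $\max u\geq c_0$. The convergence is smooth on compact subsets of $\{u>0\}$, where $A_u>0$ and $F(A_u)=\phi u^q$. In particular, $u$ is the support function of a convex body $K\ni0$. If $u(x_0)=0$, the gradient estimate gives $u(x)\leq C|x-x_0|^{1/(1-\beta)}$. So $u$ is differentiable at $x_0$ with $Du(x_0)=0$, that is, $K^{x_0}=\{0\}$. Every normal at a point of $\partial K\setminus\{0\}$ therefore lies in $\{u>0\}$, and it is unique because $A_u>0$ there. Hence $\partial K\setminus\{0\}=Du(\{u>0\})$ is smooth and strictly convex, and it satisfies \eqref{main}.
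\end{proof}

\end{document}
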